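\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}

\title{A motivic Segal completion theorem for all finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\hh}{\mathbf{h}}
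\newcommand{\sA}{\mathscr{A}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\Cech}{\check{C}}
\newcommand{\longto}{\longrightarrow}
\renewcommand{\:}{\colon}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove a motivic form of Carlsson's theorem for every finite group~$G$
whose order is invertible on the base.  After $\eta$-adic completion, the
Borel completion of the genuine motivic $G$-sphere is its completion at the
augmentation ideal of the Burnside ring and at the flag variety of a
faithful representation.  Completing at the flag variety is redundant in
topology, but not motivically.  We deduce a finite filtration of the dual
of the geometric classifying space of~$G$, indexed by abelian subgroups,
and a twisted form of the theorems of Lin and Gunawardena.
\end{abstract}

\maketitle

\tableofcontents

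\section{Introduction}

Let $G$ be a finite group, let $\Omega(G)$ be its Burnside ring, and let
$I$ be the kernel of the augmentation $\Omega(G) \to \bZ$.  Segal's
conjecture says that the map $S_G \to F(EG_+, S_G)$, from the equivariant
sphere spectrum to its Borel completion, is an $I$-adic completion.
Together with tom Dieck's splitting, it determines the stable cohomotopy
of~$BG$.  Lin~\cite{Lin80} and Gunawardena~\cite{Gun80} settled the groups
of prime order, and Adams--Gunawardena--Miller~\cite{AGM85} the elementary
abelian groups.  May--McClure~\cite{MM82} reduced the problem to groups of
prime power order, and Carlsson~\cite{Car84} finished the proof.

In motivic homotopy theory, Gepner--Heller~\cite{GH23} established the
tom Dieck splitting, and Gregersen--Rognes~\cite{GR23} proved the analogues
of the theorems of Lin and Gunawardena for the group~$\mu_\ell$, after
completion at the prime~$\ell$ and the Hopf map~$\eta$.  Here we treat all
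finite groups.  The literal translation of Carlsson's theorem is false, and
we show that one further completion corrects it.

Throughout, $S$ is an affine Noetherian scheme of finite dimension that is
essentially smooth over a field or a Dedekind domain.  Let $\bS_G$ be the
unit of the genuine equivariant stable motivic category $SH^G(S)$, let
$\EE G$ be the universal free motivic $G$-space, and let
$\BB G = \EE G/G$ be the geometric classifying space.  Let $\Fl$ be the
scheme of complete flags in a faithful representation of~$G$ over~$S$, and
let $\Cech(\Fl) = |\Fl^{\bullet+1}|$ be its \v{C}ech nerve.  A vector
bundle on a scheme has a flag Zariski locally, so there is a map
$\EE G \to \Cech(\Fl)$.

\begin{theorem} \label{thm:main}
Let $G$ be any finite group of order invertible on~$S$.  The map
$\EE G \to \Cech(\Fl)$ induces an equivalence
$$
F(\Cech(\Fl)_+, \bS_G)^\wedge_{I,\eta}
	\overset{\simeq}\longto F(\EE G_+, \bS_G)^\wedge_\eta
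$$
in $SH^G(S)$.
\end{theorem}

No roots of unity are assumed, so the theorem applies over number fields
and over $\bZ[1/|G|]$.  In topology the \v{C}ech nerve of the flag manifold
is the universal space for the family of abelian subgroups, and Carlsson's
theorem implies that it may be replaced by a point, cf.~\cite{AHJM88}.
Proposition~\ref{prop:needed} shows that this replacement is not possible
motivically, for any nonabelian group of prime power order over~$\bC$.

The fixed points of the right hand side are the $\eta$-completion of the
functional dual $D(\BB G_+)$, whose homotopy is the stable cohomotopy
of~$\BB G$.  The left hand side can be analyzed by isotropy separation.
For a subgroup $A \subset G$ with normalizer~$N$ and centralizer~$C$, let
$WA = N/A$.  We write $(-)_{\hh W}$ for motivic homotopy orbits, formed
with $\EE W$, and $(-)^{hW}$ for ordinary homotopy fixed points.

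\begin{theorem} \label{thm:filtration}
Let $G$ be as above, and let $\ell$ be a prime invertible on~$S$.  After
$(\ell,\eta)$-adic completion, $D(\BB G_+)$ has a finite filtration with
one quotient
$$
\gr_A = \Tot \bigl( D((\Fl^A)^{\bullet+1}_+)_{\hh WA} \bigr)
$$
for each conjugacy class of abelian $\ell$-subgroups $A \subset G$, and
the following hold.

(a) The bottom term is $\gr_1 \simeq \BB G_+$.

(b) If $S$ contains a primitive $|G|$-th root of unity and
$A \cap [C,C] = 1$, then $\gr_A \simeq (\BB(C/A)_+)^{h(N/C)}$.
\end{theorem}

For the dihedral group~$D_8$ over~$\bC$, the seven quotients are
$\BB D_{8+}$, two copies of $\BB C_{2+}$, three copies of $\bS^{hC_2}$,
and one term for the center.  We do not determine the extensions.  When $A$
meets $[C,C]$, as this center does, $\gr_A$ remains a totalization, which
is governed by Severi--Brauer schemes.  The simplest instance of this is a
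twisted form of the Gregersen--Rognes theorem.

\begin{corollary} \label{cor:gerbe}
Let $k$ be a field containing a primitive $\ell$-th root of unity, and let
$a, b \in k^\times$.  Let $\mathscr{G}$ be the $\mu_\ell$-gerbe and $Y$ the
Severi--Brauer variety of the cyclic algebra $(a,b)$ of degree~$\ell$.
After $(\ell,\eta)$-adic completion there is a cofiber sequence
$$
\BB\mathscr{G}_+ \longto D(\BB\mathscr{G}_+) \longto D(\Cech(Y)_+)
$$
in $SH(k)$, where $\BB\mathscr{G}$ is the geometric classifying space
of~$\mathscr{G}$.
\end{corollary}

When the algebra is split, $\Cech(Y)$ is contractible and the third term is
the sphere.

Section~\ref{sec:equivariant} collects the equivariant foundations.  In
Section~\ref{sec:Singer} we filter the localized cohomology of
$\BB\mu_\ell \times (\bP^\infty)^r$ by the motivic Singer constructions
of~\cite{GR23}.  The use of the invariants $t^\ell - v^{\ell-1} t$ for this
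purpose is modeled on~\cite{AGM85}.  In Section~\ref{sec:Thom} we turn the
filtration into a connectivity estimate, which proves the Segal conjecture
for a class of infinite $\mu_\ell$-equivariant Thom spectra.  In
Section~\ref{sec:diagonalizable} we deduce it for diagonalizable
$\ell$-groups, and for quotient stacks with enough line bundles.  The link
between the Segal conjecture and equivariant classifying spaces that we
exploit there is due to Lewis--May--McClure~\cite{LMM82}.

Theorem~\ref{thm:main} is proved in Section~\ref{sec:completion}, by a
transfer argument in the manner of~\cite{MM82}.  Passing to a flag manifold
to make stabilizers abelian is an idea of Quillen~\cite{Qui71}, developed
for complex oriented theories in~\cite{HKR00} and~\cite{MNN17}.
Section~\ref{sec:cohomotopy} contains the proofs of
Theorem~\ref{thm:filtration} and Corollary~\ref{cor:gerbe}, and
Section~\ref{sec:needed} shows that the flag variety cannot be omitted.

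\section{Equivariant motivic spectra}
\label{sec:equivariant}

We consider stacks $\sX = [X/G]$, where $G$ is a finite \'etale group
scheme of order invertible on~$S$ and $X$ is smooth and quasi-projective
over~$S$.  Hoyois's category $SH^G(X)$ depends only on~$\sX$, and is also
denoted $SH(\sX)$.  We omit $\Sigma^\infty$ from the notation, and use the
following facts from~\cite{Hoy17} and~\cite{KR24}.

Each morphism~$f$ of such stacks induces an adjunction $(f^*, f_*)$.  If
$f$ is smooth and representable, then $f^*$ has a left adjoint satisfying
base change and the projection formula.  Hence $f^*$ then commutes with
limits, function spectra and direct images.  Vanishing of an object is a
Zariski local condition.  The category $SH^G(S)$ is generated by the
compact objects $T^{-V} \wedge X_+$, for smooth affine $G$-schemes~$X$ and
representations~$V$, and homotopy purity holds.  If $X$ is smooth and
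projective, then $X_+$ is dualizable, and its dual is the Thom spectrum of
the negative of its tangent bundle.

For a vector bundle~$V$ on~$\sX$, with zero section complement $E_0(V)$,
there is a cofiber sequence
$$
E_0(V)_+ \longto \bS \overset{a_V}\longto T^V \,.
$$
A nowhere vanishing section of~$V$ makes $a_V$ null.  Thus
$T^{\infty V} = \colim_m T^{mV}$ is zero if such sections exist Zariski
locally on~$\sX$.

A sieve of smooth $G$-schemes defines a subpresheaf of the point, and hence
a motivic $G$-space~$\EE$, its \emph{universal space}.  This is a colimit of
members of the sieve, and $X \times \EE \simeq X$ for each member~$X$.
Hence $\EE_+ \wedge Z$ and $F(\EE_+, Z)$ vanish whenever $Z$ restricts to
zero on every member.  The free $G$-schemes give $\EE G$, and the
$G$-schemes that map to~$Y$ give $\Cech(Y)$.  Freeness means that the
quotient stack has trivial stabilizers, so the first sieve makes sense over
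any~$\sX$.  We call its universal space $\EE_{\sX}$.

\begin{definition}
Let $\Theta_{\sX} \in SH(\sX)$ be the fiber of
$\bS \to F(\EE_{\sX+}, \bS)$.  We write $\Theta_G$ when $\sX = [S/G]$.
\end{definition}

The formation of $\Theta_{\sX}$ commutes with smooth representable
pullback, and $\Theta_{\sX} = 0$ if $\sX$ is a scheme.

The next statement collects the results of Gepner and Heller on geometric
fixed points, the Adams isomorphism and adjacent families of subgroups,
together with the relative form of their splitting theorem.

\begin{theorem}[{\cite[\S\S3--7]{GH23}}] \label{thm:GH}
Let $G$ be a constant finite group of order invertible on~$S$.

(a) For $K \subset G$ there is a symmetric monoidal colimit-preserving
functor $\Phi^K \: SH^G(S) \to SH^{WK}(S)$ that takes the suspension
spectrum of~$X$ to that of~$X^K$.  The homotopy orbits
$Z_{\hh G} = (\EE G_+ \wedge Z)/G$ are naturally equivalent to
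$(\EE G_+ \wedge Z)^G$.

(b) A maximal chain of families of subgroups gives a finite filtration
of~$Z^G$, natural in $Z \in SH^G(S)$, with one quotient
$(\Phi^K Z)_{\hh WK}$ for each conjugacy class of subgroups~$K$.  The
bottom term is the one with $K = 1$.

(c) Let $K \subset G$ be a subgroup all of whose subgroups are normal
in~$G$.  Then
$$
(\bS_G)^K \simeq \bigvee_{B \subset K} \bigl( \EE_B/(K/B) \bigr)_+
$$
in $SH^{G/K}(S)$, where $\EE_B$ is the universal space for the smooth
$G/B$-schemes on which $K/B$ acts freely.
\end{theorem}

The completion of~$Z$ at homotopy classes $x_1, \dots, x_k$ of the sphere
is the homotopy limit of the spectra $Z/(x_1^n, \dots, x_k^n)$.  It
vanishes if and only if $Z/(x_1, \dots, x_k)$ does, and each $x_i$ acts
nilpotently on the latter spectrum.  When $\ell$ is fixed, $Z^\wedge$ means
$Z^\wedge_{\ell,\eta}$.  The Burnside ring acts on $SH^G(S)$ through the
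categorical Euler characteristics~$\chi$ of finite $G$-sets, and $I$-adic
completion means completion at generators of~$I$.  If $X$ is finite \'etale
over~$S$, then $\chi(X)$ factors through $X_+ \wedge D(X_+)$.  It therefore
acts as zero on any~$Z$ that vanishes on~$X$.

\begin{lemma} \label{lem:euler}
Let $U$ be a Noetherian scheme of finite dimension, and let
$x \in \pi_{0,0}(\bS_U)$ be an integral combination of Euler
characteristics of finite \'etale $U$-schemes, of total degree~$e$.  Then
$x - e$ acts nilpotently on $\bS_U/\eta$.  In particular, $x$ acts
invertibly on $\bS_U/(\ell,\eta)$ if $\ell \nmid e$.
\end{lemma}

\begin{proof}
By compactness it is enough to show that $\bS_U[1/(x-e)]/\eta = 0$.  This
can be checked over the residue fields of~$U$, see~\cite[Prop.~B.3]{BH21}.
Over a field, $x - e$ is an element of rank zero in the Grothendieck--Witt
ring, and hence a multiple of~$\eta$, by Morel's theorem~\cite{Mor12}.
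Inverting it thus inverts~$\eta$.
\end{proof}

Applying this to $U = X/G$ for all free smooth $G$-schemes~$X$ gives the
following.

\begin{corollary} \label{cor:euler}
Let $x \in \Omega(G)$ have augmentation~$e$.  If $e = 0$, then
$\EE G_+[1/x]/\eta = 0$.  If $\ell \nmid e$, then $x$ acts invertibly on
$\EE G_+/(\ell,\eta)$. \qed
\end{corollary}

\section{A filtration by Singer constructions}
\label{sec:Singer}

Fix a prime~$\ell$ invertible on~$S$, and let $d = \dim S$.  Let
$H = H\bZ/\ell$, with coefficient ring $H^{*,*}$ and Steenrod
algebra~$\sA$.  Then $H^{p,q} = 0$ for $p - q > d$.  We put
$\Sigma = \Sigma^{1,0}$ and $\Ext(M) = \Ext_{\sA}(M, H^{*,*})$.  Let
$$
\Lambda = H^{*,*}(\BB\mu_\ell)[1/v]
	= H^{*,*} \{ u^i v^k \mid i \in \{0,1\}, k \in \bZ \} \,.
$$
Here $u$ and $v = \beta(u)$ have bidegrees $(1,1)$ and $(2,1)$, and the
total power operation $P = \sum_a P^a$ satisfies $P(u) = u$ and
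$P(v) = v + v^\ell$, see~\cite{Voe03}.

Call a tower $\{Y(m)\}_m$ in $SH(S)$ \emph{admissible} if each $Y(m)$ is
bounded below in the homotopy $t$-structure and $H \wedge Y(m)$ is a wedge
of $H$-modules $\Sigma^{p,q} H$ in which, for each~$c$, only finitely many
summands have $p \le c$ or $p - q \le c$.  We then write
$Y = \holim_m Y(m)$ and $H_c^{*,*}(Y) = \colim_m H^{*,*}(Y(m))$.

\begin{theorem}[Gregersen--Rognes] \label{thm:GR}
(a) For each $\sA$-module~$N$, the Singer construction $R_\mu(N)$ has an
evaluation map $R_\mu(N) \to N$ that induces an isomorphism on~$\Ext$.  For
$N = H^{*,*}$ this is the residue map $\Sigma\Lambda \to H^{*,*}$.

(b) An admissible tower has a spectral sequence with
$E_2^{s,t,q} = \Ext^{s,t,q}(H_c^{*,*}(Y))$ that converges conditionally to
$\pi_{t-s,q}(Y^\wedge)$.

(c) If the tower is admissible and a map $\bS \to Y$ induces an isomorphism
on these $\Ext$ groups, then it induces an isomorphism
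$\pi_{*,*}(\bS^\wedge) \cong \pi_{*,*}(Y^\wedge)$.
\end{theorem}

See \cite[Cor.~6.6, Thm.~7.4]{GR23} for~(a), and
\cite[Prop.~9.2, Thm.~9.5, Prop.~9.6, Prop.~9.7]{GR23} for (b) and~(c).
Convergence rests on the theorem of Mantovani~\cite{Man21}, recalled
in~\cite[Thm.~9.5]{GR23}, that the mod~$\ell$ Adams spectral sequence of any
bounded below motivic spectrum converges conditionally to its
$(\ell,\eta)$-adic completion.

We need $R_\mu(N)$ explicitly when $N$ has an $H^{*,*}$-basis whose
$\bF_\ell$-span is preserved by the $P^a$ and annihilated by~$\beta$.  By
\cite[Lem.~6.7, Prop.~6.8]{GR23}, $R_\mu(N)$ is then free over $H^{*,*}$ on
the elements $\Sigma u^i v^k \otimes y$, with $y$ in that basis.  The
Bockstein acts on the first tensor factor, and
\begin{equation} \label{eq:Singer}
P^a(\Sigma u^i v^k \otimes y) = \sum_j \binom{k - (\ell-1)j}{a - \ell j}
	\Sigma u^i v^{k + (\ell-1)(a-j)} \otimes P^j(y) \,.
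\end{equation}

\begin{definition}
For $r \ge 1$ let
$$
M_r = H^{*,*}(\BB\mu_\ell \times (\bP^\infty)^r)[1/v]
	= \Lambda[t_1, \dots, t_r] \,,
$$
where $\beta(t_i) = 0$ and $P(t_i) = t_i + t_i^\ell$.  Let
$s_i = t_i - v^{1-\ell} t_i^\ell$, in bidegree $(2,1)$.
\end{definition}

\begin{proposition} \label{prop:Singer-filtration}
For $n \ge 0$ the ideal $s_r^n M_r$ is an $\sA$-submodule, and
$\Sigma s_r^n M_r$ has a finite filtration with each quotient isomorphic to
$R_\mu(N)$, where $N = t_r^n H^{*,*}[t_1, \dots, t_r]$.
\end{proposition}

\begin{proof}
The subring $\bF_\ell[v^{\pm1}, t_1, \dots, t_r]$ is preserved by the $P^a$
and annihilated by~$\beta$.  The Cartan formula therefore reads
$P(xy) = P(x)P(y)$ when $y$ lies in this subring, also for $\ell = 2$.  Put
$w = 1 + v^{\ell-1}$ and $z_i = t_i/v$, so that $s_i = v(z_i - z_i^\ell)$.
From $P(v) = vw$ and $P(t_i) = t_i w - s_i v^{\ell-1}$ we obtain
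\begin{equation} \label{eq:Pz}
P(z_i) = z_i - s_i v^{\ell-2} w^{-1}
\qquad\text{and}\qquad
P(s_i) = s_i + s_i^\ell \, v^{(\ell-1)^2} w^{1-\ell} \,,
\end{equation}
where $w^{-1}$ is expanded as a power series in~$v$.  It follows that
$s_r^n M_r$ and $M' = s_r^n \Lambda[s_1, \dots, s_r]$ are $\sA$-submodules.

For a polynomial~$y$ over $\bF_\ell$ in the $t_i$, let $y(s)$ be the result
of substituting $s_i$ for~$t_i$.  The second formula in~\eqref{eq:Pz} gives
$$
P(u^i v^k y(s)) = \sum_j u^i v^{k + (\ell-1)^2 j} \,
	w^{k - (\ell-1)j} \, (P^j y)(s) \,.
$$
The component $P^a$ is obtained by taking the term in
$(v^{\ell-1})^{a - \ell j}$ from the power of~$w$, and the result agrees
with~\eqref{eq:Singer}.  Hence the $H^{*,*}$-linear isomorphism
$$
R_\mu(N) \longto \Sigma M' \,, \qquad
\Sigma u^i v^k \otimes y \longmapsto \Sigma u^i v^k y(s) \,,
$$
commutes with $\beta$ and the $P^a$ on the $\bF_\ell$-span of the monomial
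basis.  This span is preserved by these operations, and their composites
generate $\sA$ as a left $H^{*,*}$-module.  So the isomorphism is
$\sA$-linear.

Since $z_i^\ell = z_i - s_i/v$, the module $s_r^n M_r$ is the direct sum of
the groups $M' z_1^{j_1} \dotsm z_r^{j_r}$ with $0 \le j_i < \ell$.  Order
these monomials lexicographically.  By the first formula in~\eqref{eq:Pz},
the initial segments give $\sA$-submodules, and each successive quotient is
isomorphic to~$M'$.
\end{proof}

\begin{lemma} \label{lem:connectivity}
(a) If $Y$ is the Thom spectrum of a vector bundle of rank at least~$n$
over $(\bP^\infty)^r$, then $\Ext^{s,t,q}(H^{*,*}(Y)) = 0$ for
$t - s - q < n - d$.  The same vanishing holds for $\Sigma s_r^n M_r$.

(b) If an admissible tower has $\Ext^{s,t,q}(H_c^{*,*}(Y)) = 0$ for
$t - s - q < c$, then $\pi_{p,q}(Y^\wedge) = 0$ for $p - q < c - 1$.
\end{lemma}

\begin{proof}
(a) The $H$-module $H \wedge Y$ is a wedge of copies of $\Sigma^{2j,j} H$
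with $j \ge n$.  Every monomial other than~$1$ in the dual Steenrod algebra
has topological degree greater than its weight.  Hence each layer of the
canonical Adams resolution of~$Y$ is a wedge of copies of $\Sigma^{p,q} H$
with $p - q \ge n$, and the $E_1$-term already vanishes in the stated
range.  This applies to the module~$N$ of
Proposition~\ref{prop:Singer-filtration}, so the second claim follows from
that proposition and Theorem~\ref{thm:GR}(a).

(b) Let $\dots \to W_1 \to W_0 = Y^\wedge$ be the tower defining the
spectral sequence, extended by $W_{-1} = W_0$.  Let $D^s$ be the image of
$\pi_{p,q}(W_{s+1})$ in $\pi_{p,q}(W_s)$.  The $E_2$-term vanishes in the
stems $(p,q)$ and $(p+1,q)$, so the derived exact couple shows that all the
maps $D^{s+1} \to D^s$ are isomorphisms.  Thus
$\pi_{p,q}(Y^\wedge) = D^{-1} \cong \lim_s \pi_{p,q}(W_s)$, which is zero by
conditional convergence.
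\end{proof}

\section{Some equivariant Thom spectra}
\label{sec:Thom}

In this section $S$ contains a primitive $\ell$-th root of unity, so that
$Q = \mu_\ell$ is constant.  Let $L$ be its tautological character, and let
$\rho = 1 \oplus L \oplus \dots \oplus L^{\ell-1}$.  For $Z \in SH^Q(S)$ put
$$
\theta(Z) = F(T^{\infty L}, Z)^Q = \holim_m \, (T^{-mL} \wedge Z)^Q \,.
$$
Theorem~\ref{thm:GH}(b) gives a cofiber sequence
\begin{equation} \label{eq:Tate}
\theta(Z) \longto \Phi^Q Z \overset{\partial}\longto
	t(Z) = \holim_m \, \Sigma (T^{-mL} \wedge Z)_{\hh Q} \,.
\end{equation}
The spectrum $T^{\infty L}$ vanishes on free $Q$-schemes, so $a_\psi$ acts
invertibly on it for each nontrivial character~$\psi$.  Hence
\begin{equation} \label{eq:periodic}
\theta(T^V \wedge Z) \simeq T^{V^Q} \wedge \theta(Z)
\end{equation}
for every representation~$V$.

All of these constructions commute with restriction to a smooth affine
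$S$-scheme, and such a scheme again satisfies our hypotheses on~$S$.  In
the two proofs below it is therefore enough to show that $\pi_{*,*}$
vanishes, with $S$ connected.

The first result is essentially the main theorem of~\cite{GR23}.  The map
used there is constructed differently from~$\partial$, so we check that the
argument applies.

\begin{proposition} \label{prop:Lin}
$\theta(\bS_Q)^\wedge = 0$.
\end{proposition}

\begin{proof}
The spectrum $Y(m) = \Sigma (T^{-mL})_{\hh Q}$ is the suspended Thom
spectrum of $-mL$ over $\BB\mu_\ell$.  This tower is admissible, with
continuous cohomology $\Sigma\Lambda$, as in~\cite[\S10]{GR23}.  By
Theorem~\ref{thm:GR}(a) for $\Ext^0$, the homomorphism
$\partial^* \: \Sigma\Lambda \to H^{*,*}$ is $c$ times the residue, for
some $c \in H^{0,0} = \bF_\ell$.  By Theorem~\ref{thm:GR}(c) it suffices to
show that $c \ne 0$.

Suppose that $c = 0$.  Then $\bS \to Y(1)$ is zero in cohomology, hence in
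homology.  So $1 \in H_{0,0}(\Phi^Q T^{-L})$ lifts to a class
$x \in H_{0,0}((T^{-L})^Q)$.  The class $1 - a_L x$ in $H_{0,0}((\bS_Q)^Q)$
has trivial geometric fixed points, and so comes from $H_{0,0}(\BB Q_+)$.
The forgetful map $(\bS_Q)^Q \to \bS$ takes it to~$1$, since $a_L$ is
nonequivariantly null.  Thus the transfer
$\BB Q_+ \to (\bS_Q)^Q \to \bS$ is nonzero in homology.  But the transfer
has degree~$\ell$ at the base point, so its composite with $\bS \to H$ is
zero in $H^{0,0}(\BB Q) = \bF_\ell$.  This is a contradiction.
\end{proof}

Let $\bP = \bP(\infty\rho)$ be the $Q$-equivariant infinite projective
space.

\begin{proposition} \label{prop:Thom}
Let each of $\xi_1, \dots, \xi_r$ be either the zero bundle on~$\bP$ or a
line bundle $\sO(\ell b) \otimes L^e$ with $b, e \in \bZ$.  Then
$Z = Th(\xi_1) \wedge \dots \wedge Th(\xi_r)$ satisfies
$\theta(Z)^\wedge = 0$.
\end{proposition}

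\begin{proof}
We use induction on~$r$, the case $r = 0$ being Proposition~\ref{prop:Lin}.
Write $Z = Z' \wedge Th(\xi_r)$, and let
$$
Z_n = Z' \wedge Th(\xi_r \oplus n (\sO(1) \otimes \rho)) \,.
$$

We first show that $\theta(Z)^\wedge \simeq \theta(Z_n)^\wedge$.  Let $\xi$
be any sum of line bundles $\sO(b) \otimes L^e$, and let
$\lambda = \sO(1) \otimes L^j$.  There is a cofiber sequence
$$
Th(\xi|E_0(\lambda)) \longto Th(\xi) \longto Th(\xi \oplus \lambda) \,.
$$
Here $E_0(\lambda) \cong E_0(\lambda^{-1})$ is the complement of the origin
in $\infty\rho \otimes L^{-j} \cong \infty\rho$.  It is stably
contractible, because $\rho$ has a trivial summand.  The restriction
of~$\xi$ to it is pulled back from a representation~$V$, so the first term
is~$T^V$.  By~\eqref{eq:periodic} and the inductive hypothesis,
$\theta(Z' \wedge T^V)^\wedge = 0$.  Adding one line bundle at a time
proves the claim.

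Next we estimate the other two terms of~\eqref{eq:Tate} for~$Z_n$.  The
fixed locus $\bP^Q$ consists of $\ell$ copies of $\bP^\infty$, and on each
of them the fixed part of $\sO(1) \otimes \rho$ has rank one.  So
$\Phi^Q Z_n$ is a finite wedge of Thom spectra of bundles of rank at
least~$n$ over $(\bP^\infty)^r$.  Lemma~\ref{lem:connectivity}, applied to
a constant tower, gives $\pi_{p,q}((\Phi^Q Z_n)^\wedge) = 0$ for
$p - q < n - d - 1$.

The tower defining $t(Z_n)$ consists of suspended Thom spectra over
$(\bP^{\times r})_{\hh Q}$.  By the projective bundle formula this space
has cohomology $H^{*,*}(\BB\mu_\ell)[t_1, \dots, t_r]$, where $t_i$ is the
first Chern class of $\sO(1)$ on the $i$-th factor, and the tower is
admissible.  The Thom class~$U$ of a line bundle with first Chern class~$c$
satisfies $\beta(U) = 0$ and $P(U) = (1 + c^{\ell-1}) U$.  The first Chern
class of $\sO(\ell b) \otimes L^e$ is~$ev$.  Its Thom class therefore
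transforms like~$v$ if $\ell \nmid e$, and like $\Sigma^{2,1} 1$ if
$\ell \mid e$.  The Thom class of $\sO(1) \otimes \rho$ on the last factor
transforms like
$$
\prod_{j \in \bF_\ell} (t_r + jv) = - v^{\ell-1} s_r \,.
$$
Passage to the colimit over~$m$ inverts~$v$.  Hence
$H_c^{*,*}(t(Z_n)) \cong \Sigma^{2k,k} \Sigma s_r^n M_r$ as an
$\sA$-module, for some $k \ge 0$.  Lemma~\ref{lem:connectivity} gives
$\pi_{p,q}(t(Z_n)^\wedge) = 0$ for $p - q < n - d - 1$.

We conclude that $\pi_{p,q}(\theta(Z)^\wedge) = 0$ for
$p - q < n - d - 2$.  Since $n$ was arbitrary, all of these groups vanish.
\end{proof}

\section{Diagonalizable stabilizers}
\label{sec:diagonalizable}

We no longer assume that $S$ contains roots of unity.  Say that $[X/G]$
\emph{has enough line bundles} if there are equivariant line bundles
$L_1, \dots, L_n$ on~$X$ such that the stabilizer of each geometric point
acts faithfully on the fiber of $L_1 \oplus \dots \oplus L_n$.

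\begin{lemma} \label{lem:local}
Let $x$ be a geometric point of~$X$, with stabilizer~$G_x$.

(a) If $G_x$ acts trivially on the fiber of an equivariant line
bundle~$\lambda$, then $\lambda$ has a nowhere vanishing invariant section
on an invariant open neighborhood of~$x$.

(b) If $[X/G]$ has enough line bundles, then $x$ has an invariant open
neighborhood~$X'$ with $[X'/G] \cong [U/A]$, where $U$ is smooth and affine
and $A$ is diagonalizable of order~$|G_x|$.
\end{lemma}

\begin{proof}
We may assume that $X$ is affine.

(a) Let $k$ be the algebraically closed field over which $x$ is defined.
The orbit of~$x$ is closed in~$X_k$, and $\lambda$ has a nowhere vanishing
invariant section on it.  Since $|G|$ is invertible, taking invariants is
exact and commutes with base change.  Hence this section extends to an
element of $\Gamma(X, \lambda)^G \otimes_{\sO(S)} k$, and so some element
of $\Gamma(X, \lambda)^G$ is nonzero at~$x$.

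(b) The $L_i$ define a surjection from $\bZ^n$ to the character group
of~$G_x$.  Let $R$ be its kernel, and let $A \subset \bG_m^n$ have
character group $\bZ^n/R$.  By~(a), the line bundles corresponding to a
basis of~$R$ can be equivariantly trivialized on an invariant affine
neighborhood~$X'$ of~$x$.  These trivializations reduce the equivariant
$\bG_m^n$-torsor defined by the $L_i$ to an equivariant $A$-torsor
$X'' \to X'$.  The faithfulness assumption says that $G$ acts freely
on~$X''$.  Thus $U = X''/G$ is a smooth affine scheme, and
$[X'/G] \cong [X''/(G \times A)] \cong [U/A]$.
\end{proof}

\begin{lemma} \label{lem:pushforward}
Suppose that $S$ contains a primitive $\ell$-th root of unity~$\zeta$.  Let
$A$ be a finite diagonalizable $\ell$-group, let $L \: A \to Q$ be a
character of order~$\ell$, and let $\pi \: [S/A] \to [S/Q]$ be the induced
map.  Then $\theta(\pi_* \bS_A)^\wedge = 0$.
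\end{lemma}

\begin{proof}
Let $K$ be the kernel of~$L$.  We first observe that the splitting of
$\pi_* \bS_A = (\bS_A)^K$ in Theorem~\ref{thm:GH}(c) remains valid,
although $A$ need not be constant.  Let $\ell^e$ be the exponent of~$A$.
The scheme~$S'$ of $\ell^{e-1}$-th roots of~$\zeta$ is a torsor over~$S$
for the $\ell$-group
$\Gamma = \ker((\bZ/\ell^e)^\times \to (\bZ/\ell)^\times)$.  Over~$S'$ the
group~$A$ becomes a constant group~$A_0$, on which $\Gamma$ acts by
scalars.  Thus $[S/A] = [S'/(A_0 \rtimes \Gamma)]$ and
$[S/Q] = [S'/(Q \times \Gamma)]$, and $\pi$ is a finite \'etale base change
of
$$
[S/(A_0 \rtimes \Gamma)] \longto [S/(Q \times \Gamma)] \,.
$$
Every subgroup of~$A_0$ is normal in $A_0 \rtimes \Gamma$.  So
Theorem~\ref{thm:GH}(c) applies to the last map, and smooth base change
gives the splitting for~$\pi$.

After replacing $A$ by $A/B$, it remains to show that
$\theta((\EE/K)_+)^\wedge = 0$, where $\EE$ is the universal space for
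$K$-free $A$-schemes.  Write $K = \mu_{n_1} \times \dots \times \mu_{n_r}$,
with $r \ge 0$ and each $n_i$ divisible by~$\ell$.  Extend the projections
to characters $\psi_i$ of~$A$.  Then $\psi_i^{n_i} = L^{e_i}$ for some
integers~$e_i$.  The group $K$ acts freely on
$$
E = \prod_{i=1}^r E_0(\infty\rho \otimes \psi_i) \,.
$$
On a $K$-free $A$-scheme~$X$ each stabilizer embeds in~$Q$, and so acts
trivially on some summand $L^j \otimes \psi_i$ of $\rho \otimes \psi_i$.
By Lemma~\ref{lem:local}(a), $T^{\infty\rho \otimes \psi_i}$ vanishes
on~$X$.  Hence $E$ is stably contractible over $[X/A] = [(X/K)/Q]$.  Since
$\EE$ is contractible over~$E$, both projections
$$
(\EE/K)_+ \longleftarrow ((\EE \times E)/K)_+ \longto (E/K)_+
$$
are equivalences in $SH^Q(S)$.

The $i$-th factor of~$E$ is the zero section complement in the line bundle
$\sO(-1) \otimes \psi_i$ over~$\bP$.  Its quotient by $\mu_{n_i}$ is
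$E_0(\xi_i)$, where $\xi_i = \sO(-n_i) \otimes L^{e_i}$.  So $(E/K)_+$ is
the smash product of the fibers of the maps $\bP_+ \to Th(\xi_i)$, and
Proposition~\ref{prop:Thom} applies.
\end{proof}

\begin{theorem} \label{thm:diagonalizable}
Let $\ell$ be invertible on~$S$.  If $\sX = [X/G]$ has enough line bundles,
and all its stabilizers are $\ell$-groups, then $\Theta_{\sX}^\wedge = 0$.
\end{theorem}

\begin{proof}
We use induction on the largest order of a stabilizer, for all bases at
once.  By Lemma~\ref{lem:local}(b) and smooth pullback it suffices to treat
$\sX = [S/A]$, for a nontrivial diagonalizable $\ell$-group~$A$.  Let
$Z = \Theta_A/(\ell,\eta)$.  The scheme of primitive $\ell$-th roots of
unity has degree $\ell-1$ over~$S$, so by Lemma~\ref{lem:euler} its Euler
characteristic acts invertibly on~$Z$.  We may therefore assume that $S$
contains such a root.

By induction, $Z$ vanishes on every smooth $A$-scheme without fixed points.
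In particular it vanishes on $E_0(\psi)$ for each nontrivial
character~$\psi$, so $a_\psi$ acts invertibly on~$Z$.  Consider a generator
$T^{-V} \wedge U_+$ of $SH^A(S)$.  Since $Z$ vanishes on $U \setminus U^A$,
purity identifies the maps from this generator to~$Z$ with the maps from
$T^{-V} \wedge Th(\nu)$, where $\nu$ is the normal bundle of~$U^A$.  Zariski
locally on~$U^A$, the bundle~$\nu$ is a sum of characters.  Using the
invertibility of the~$a_\psi$ and Zariski descent, we see that $Z = 0$ if
$Z^A = 0$ in $SH(S)$.

Choose a character~$L$ of order~$\ell$.  As $a_L$ acts invertibly,
$Z \simeq F(T^{\infty L}, Z)$.  Moreover
$T^{\infty L} \wedge \EE A_+ = 0$, so
$F(T^{\infty L}, \Theta_A) \simeq F(T^{\infty L}, \bS_A)$.  Hence
$$
Z^A \simeq F(T^{\infty L}, \bS_A)^A/(\ell,\eta)
	\simeq \theta(\pi_* \bS_A)/(\ell,\eta) \,,
$$
which is zero by Lemma~\ref{lem:pushforward}.
\end{proof}

\section{The completion theorem}
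\label{sec:completion}

From now on $G$ is a constant finite group of order invertible on~$S$, and
$\Fl$ is the flag scheme of a faithful representation~$V$.

\begin{lemma} \label{lem:flag}
For each subgroup $K \subset G$, the stack $[\Fl/K]$ has enough line
bundles.  In particular, $\Fl^K$ is empty if $K$ is not abelian.
\end{lemma}

\begin{proof}
Take the successive quotients of the tautological flag.  An element that
fixes a flag and acts trivially on these quotients is unipotent.  Its order
is invertible, so it acts trivially on~$V$, and is the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $x \in I$, the spectrum $F(\EE G_+[1/x], \bS_G)$ vanishes
modulo~$\eta$, by Corollary~\ref{cor:euler}.  Hence
$F(\EE G_+, \bS_G)^\wedge_\eta$ is already $I$-complete.  Since
$\EE G \times \Cech(\Fl) \simeq \EE G$, the fiber of the map in the theorem
is $F(\Cech(\Fl)_+, \Theta_G)^\wedge_{I,\eta}$.  Let $x_1, \dots, x_k$
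generate~$I$, and put
$$
Z = D(\Fl_+) \wedge \Theta_G/(x_1, \dots, x_k, \eta) \,.
$$
Modulo $(x_1, \dots, x_k, \eta)$ the fiber is the totalization of the
spectra $D(\Fl^n_+) \wedge Z$, for $n \ge 0$.  It therefore suffices to show
that $Z = 0$.

For $K \subset G$, the element $[G/K] - |G:K|$ lies in~$I$, so it acts
nilpotently on~$Z$.  Let $\ell$ divide~$|G|$, and let $K$ be a Sylow
$\ell$-subgroup.  Then $[G/K]$ acts invertibly on $Z/\ell$.  On the other
hand, $\Theta_K/(\ell,\eta)$ vanishes on~$\Fl$, by Lemma~\ref{lem:flag} and
Theorem~\ref{thm:diagonalizable}.  So $Z/\ell$ restricts to zero in
$SH^K(S)$, and $[G/K]$ acts on it as zero.  Thus $Z/\ell = 0$.

It follows that $|G|$ acts invertibly on~$Z$, and then so does $[G/1]$.
But $\Theta_G$ is nonequivariantly trivial, so $[G/1]$ acts as zero.  Hence
$Z = 0$.
\end{proof}

\section{The cohomotopy of classifying spaces}
\label{sec:cohomotopy}

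Fix a prime~$\ell$ invertible on~$S$.

\begin{definition}
For a finite group~$W$ of order invertible on~$S$, and smooth projective
$W$-schemes $X$ and~$Y$, let
$$
\sD_W(X; Y) = \Tot \bigl( D((X \times Y^{\bullet+1})_+)_{\hh W} \bigr)
	\simeq F(\Cech(Y)_+, \EE W_+ \wedge D(X_+))^W \,.
$$
\end{definition}

The second expression comes from dualizability and the Adams isomorphism.
It shows that $\sD_W(X; Y)$ depends on~$Y$ only through $\Cech(Y)$.  We
write $X_{\hh G} = (\EE G \times X)/G$.

\begin{theorem} \label{thm:filtration-X}
For each smooth projective $G$-scheme~$X$, the spectrum
$D((X_{\hh G})_+)^\wedge$ has a finite filtration with one quotient
$\sD_{WA}(X^A; \Fl^A)^\wedge$ for each conjugacy class of abelian
$\ell$-subgroups $A \subset G$.  The bottom term is the one with $A = 1$.
\end{theorem}

\begin{proof}
Apply $F(X_+, -)^G$ and $\ell$-adic completion to Theorem~\ref{thm:main}.
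This gives
$$
D((X_{\hh G})_+)^\wedge \simeq
	\bigl( \Tot D((X \times \Fl^{\bullet+1})_+)^G \bigr)^\wedge_{I,\ell,\eta} \,.
$$
Filter the cosimplicial spectrum by Theorem~\ref{thm:GH}(b).  Since
$\Phi^K$ preserves duals of dualizable objects, the totalization acquires
a finite filtration with quotients $Z_K = \sD_{WK}(X^K; \Fl^K)$.  By
Lemma~\ref{lem:flag}, $Z_K = 0$ unless $K$ is abelian.

It remains to find the effect of $I$-adic completion on
$Z_K/(\ell,\eta)$.  An element $x \in \Omega(G)$ acts on it through
$x^K \in \Omega(WK)$.  By Corollary~\ref{cor:euler}, this action is
invertible if the virtual cardinality $|x^K|$ is prime to~$\ell$.

If $K$ is not an $\ell$-group, let $x = [G/P] - |G:P|$, where $P$ is a
Sylow $\ell$-subgroup.  Then $x \in I$ and $|x^K| = -|G:P|$.  So $x$ acts
invertibly, and the $I$-adic completion is zero.

If $K$ is an $\ell$-group, then $\ell$ divides $|x^K|$ for all $x \in I$.
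The ring $\Omega(G)/\ell$ is finite, so some power $x^n$ with $n \ge 1$ is
idempotent in it.  Then $1 - x^n$ acts invertibly, while
$x^n(1 - x^n) \in \ell\,\Omega(G)$ acts nilpotently.  Hence $x$ acts
nilpotently, and $I$-adic completion has no effect.
\end{proof}

To simplify the quotients we use a splitting principle.  By an
\emph{iterated projective bundle} we mean a composite of projectivizations
of equivariant vector bundles of positive rank.

\begin{proposition} \label{prop:splitting}
If $Y' \to Y$ is an iterated projective bundle of smooth projective
$W$-schemes, then $\sD_W(X; Y)^\wedge \simeq \sD_W(X; Y')^\wedge$.
\end{proposition}

\begin{proof}
Since $\Cech(Y) \times \Cech(Y') \simeq \Cech(Y')$, we have
$\sD_W(X; Y') \simeq \Tot \sD_W(X \times Y^{\bullet+1}; Y')$.  So it
suffices to show that $D(X_+)_{\hh W} \to \sD_W(X; Y')$ becomes an
equivalence after completion, whenever $X$ admits a map to~$Y$.  Let $J$ be
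the fiber of $\bS_W \to D(Y'_+)$.  By \cite[Prop.~2.14]{MNN17}, the fiber of
the map in question is the homotopy limit of the tower
$$
Z_j = (D(X_+) \wedge J^{\wedge j})_{\hh W} \,.
$$
Each $Z_j$ is bounded below, since it is a finite extension of shifts of
homotopy orbits of Thom spectra.

We claim that the maps $H \wedge Z_{j+1} \to H \wedge Z_j$ are null.  This
will follow if $D(X_+) \to D((X \times Y')_+)$ has a retraction after
smashing with $\EE W_+ \wedge H$.  It is enough to find a retraction for
the composite map to $D((X \times_Y Y')_+)$, and hence, by iteration, for
the map $D(X_+) \to D(\bP(\xi)_+)$ given by a single equivariant vector
bundle~$\xi$ of rank $n \ge 1$.  Let $H' = F(\EE W_+, H)$.  The powers of
the first Chern class of $\sO(1)$ define a map of $H'$-modules
$$
\bigvee_{i=0}^{n-1} \Sigma^{-2i,-i} H' \wedge D(X_+)
	\longto H' \wedge D(\bP(\xi)_+) \,.
$$
By the projective bundle formula it is an equivalence on each free
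$W$-scheme, and so becomes an equivalence after smashing with $\EE W_+$.
As $\EE W_+ \wedge H' \simeq \EE W_+ \wedge H$, projection to the summand
$i = 0$ is the required retraction.

Let $\dots \to \bS_1 \to \bS_0 = \bS$ be the canonical mod~$\ell$ Adams
resolution.  Mantovani's theorem, applied over every smooth affine
$S$-scheme, gives
$Z_j^\wedge \simeq \holim_s (\bS/\bS_s \wedge Z_j)^\wedge$.  For fixed~$s$,
the spectrum $\bS/\bS_s$ is a finite extension of the spectra
$H \wedge \bS_i$.  So $\holim_j \bS/\bS_s \wedge Z_j = 0$, by the claim.
Interchanging the two limits gives $(\holim_j Z_j)^\wedge = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filtration}]
The filtration is the case $X = S$ of Theorem~\ref{thm:filtration-X}.
Part~(a) follows from Proposition~\ref{prop:splitting} for $\Fl \to S$.

For~(b), let $W = WA$.  We may assume that $S$ is connected.  Write
$V = \bigoplus_\psi V_\psi$ as the sum of its nonzero eigenspaces for~$A$.
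An $A$-fixed flag determines the sequence of characters by which $A$ acts
on its successive quotients.  The flags with a given sequence form a copy
of $\prod_\psi \Fl(V_\psi)$.  The group~$C$ preserves each copy.  The group
$N/C$ permutes them freely, because the characters~$\psi$ generate the
character group of~$A$.  Hence $\Fl^A$ is a nonempty disjoint union of
copies of $W \times_{C/A} \prod_\psi \Fl(V_\psi)$, and has the same
\v{C}ech nerve as one such copy.

If $A \cap [C,C] = 1$, then each $\psi$ extends to a character $\psi'$
of~$C$.  Then $\Fl(V_\psi)$ is the flag scheme of the $C/A$-representation
$V_\psi \otimes \psi'^{-1}$.  Proposition~\ref{prop:splitting} now gives
$\gr_A^\wedge \simeq \sD_W(S; N/C)^\wedge$.  Finally, $\Cech(N/C)$ is the
simplicial contractible free $N/C$-space, so
$$
\sD_W(S; N/C) \simeq \bigl( (\EE W_+)^{C/A} \bigr)^{h(N/C)}
	\simeq (\BB(C/A)_+)^{h(N/C)} \,. \qedhere
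$$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gerbe}]
Let $G \subset GL_\ell(k)$ be generated by a cyclic permutation matrix and
by the diagonal matrix with entries $1, \zeta, \dots, \zeta^{\ell-1}$, where
$\zeta$ is a primitive $\ell$-th root of unity.  Let $V = k^\ell$.  The
center of~$G$ is $A = \mu_\ell$, and $W = G/A$ is $\mu_\ell \times \mu_\ell$.
Let $X$ be the $W$-torsor of $\ell$-th roots of $a$ and~$b$.  Then
$\mathscr{G} = [X/G]$, $\BB\mathscr{G} = X_{\hh G}$ and
$Y = (X \times \bP(V))/W$.

Only the subgroups $1$ and~$A$ have fixed points in~$X$, so the filtration
of Theorem~\ref{thm:filtration-X} has two quotients.  By
Proposition~\ref{prop:splitting} and the self-duality of~$X_+$, the first is
$(\BB\mathscr{G}_+)^\wedge$.  For the second, note that
$\Fl^A = \Fl \to \bP(V)$ is the flag bundle of
$(V/\sO(-1)) \otimes \sO(1)$, on which $A$ acts trivially.  So the second
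quotient is $\sD_W(X; \bP(V))^\wedge$.  The $W$-scheme
$X \times \bP(V)^{n+1}$ is free, with quotient~$Y^{n+1}$.  Hence the
homotopy orbits of its dual agree with the fixed points, which are
$D(Y^{n+1}_+)$.  The totalization is $D(\Cech(Y)_+)$.
\end{proof}

\section{The flag variety is needed}
\label{sec:needed}

\begin{proposition} \label{prop:needed}
Let $S = \Spec \bC$, and let $G$ be a nonabelian $\ell$-group.  Then
$\Theta_G^\wedge \ne 0$, and the map
$(\bS_G)^\wedge_{I,\eta} \to F(\EE G_+, \bS_G)^\wedge_\eta$ is not an
equivalence.
\end{proposition}

Since $\pi_{-1,-1}(\bS) = \bC^\times$, a compatible system of primitive
$\ell$-power roots of unity lifts to a class
$\tau \in \pi_{0,-1}(\bS^\wedge_\ell)$, which maps to a generator
of~$H^{0,1}$.  It acts naturally on $\ell$-complete spectra.  Let
$E = \bS/(\ell,\eta,\tau)$.  This spectrum is dualizable, and its unit
$\bS \to E$ is nonzero in homology.  Let $n = \dim V$.

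\begin{lemma} \label{lem:Chow}
Let $J$ be the cofiber of $\Fl_+ \to \bS_G$.  If $j > n^2 + 1$, then every
map $\EE G_+ \wedge J^{\wedge j} \to T^{V'} \wedge E$ in $SH^G(\bC)$ is
null, for every representation~$V'$.
\end{lemma}

\begin{proof}
For a smooth complex variety~$X$, the norm residue theorem~\cite{Voe11}
identifies $(H/\tau)^{p,q}(X)$ with $H^{p-q}(X, \mathscr{H}^q)$, where
$\mathscr{H}^q$ is the Zariski sheafification of mod~$\ell$ \'etale
cohomology.  This group vanishes unless $p \ge q$ and $q \le \dim X$, and so
vanishes for $2q - p > \dim X$.  The space $\BB G$ is a $GL_n/G$-bundle over
the infinite Grassmannian.  The Schubert cells filter it, with quotients
$\Sigma^{2i,i} (GL_n/G)_+$.  Hence
\begin{equation} \label{eq:Chow}
(H/\tau)^{p,q}(\BB G) = 0 \qquad\text{for $2q - p > n^2$.}
\end{equation}

The maps in the statement correspond to maps $Y \to E$, where
$Y = (T^{-V'} \wedge J^{\wedge j})_{\hh G}$.  By the Thom isomorphism and
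the projective bundle formula, used as in the proof of
Proposition~\ref{prop:splitting}, $H \wedge Y$ is a finite wedge of
$H$-modules $\Sigma^{2i+j,i} H \wedge \BB G_+$.

By theorems of Levine~\cite{Lev13}, \cite{Lev14}, the spectrum
$\bS/(\ell,\eta)$ is the limit of its slice tower, and the $q$-th slice
of~$\bS$ is a finite wedge of spectra $\Sigma^{2q-s,q} HM$, with $s \ge 0$
and $M$ a finitely generated abelian group.  So $E$ is the limit of a tower
whose layers are finite extensions of spectra $\Sigma^{2q-s,q} H/\tau$ with
$s \ge -1$.  By~\eqref{eq:Chow}, the space of maps from~$Y$ to each layer
is contractible.  The same then holds for~$E$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:needed}]
Let $\bar\rho$ be the reduced regular representation of~$G$.  The spectrum
$T^{\infty\bar\rho}$ vanishes on every $G$-scheme without fixed
points~\cite{GH23}, and so on~$\Fl$, by Lemma~\ref{lem:flag}.  By
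compactness, $a_{m\bar\rho}$ is null on $\Fl_+$ for some~$m$, and hence
extends over~$J$.  Choose $j > n^2 + 1$, and let $V' = jm\bar\rho$.  The map
$$
f \: \bS_G \longto T^{V'} \wedge E
$$
given by $a_{V'}$ and the unit extends over $J^{\wedge j}$.  By
Lemma~\ref{lem:Chow} it is null on $\EE G_+$, so it lifts to
$\Theta_G \wedge T^{V'} \wedge E$.  But $f$ is not null, because
$\Phi^G f$ is the unit of~$E$.  Thus $\Theta_G/(\ell,\eta) \ne 0$.  Since
$G$ is an $\ell$-group, $I$ is nilpotent modulo~$\ell$, and so
$(\Theta_G)^\wedge_{I,\eta} \ne 0$ as well.
\end{proof}

\end{document}
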